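\documentclass{article}
\usepackage{amssymb,amsmath,amsthm,hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}

\title{Aperiodicity and undecidability in the Kepler problem\\ with several sizes of ball}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{Introduction}

A {\em packing} is a set of non-overlapping balls in $\R^3$.
Its radii are taken from a finite list $r=(r_1,\ldots,r_n)$, whose largest term is $r_1=1$.
Its {\em density} is the upper limit, as $R\to\infty$, of the covered fraction of $[-R,R]^3$.
It has {\em proportions} $x=(x_1,\ldots,x_n)$ if the fraction of the balls in this cube that have radius $r_i$ tends to $x_i$.
The supremum of the densities of such packings is denoted by $\delta(r,x)$.
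Instead of fixing the proportions, one can give each size a mass $m_i>0$ and look for the {\em heaviest} packings, which maximize the mass per unit volume.
They are the ground states of the hard-sphere mixture with chemical potentials proportional to the $m_i$.
A {\em period} of a packing is a non-zero translation that leaves it invariant.\\

With one size, the maximal density is $\pi/\sqrt{18}$, by the theorem of Hales and Ferguson \cite{Hal05}.
It is reached by the {\em Barlow packings}, the close-packed stackings of hexagonal layers, among which is the face-centred cubic (FCC) lattice.
With several sizes, the solved cases are mostly planar, and periodic packings suffice there too.
Nine ratios allow a compact packing with two sizes of disc \cite{Ken06}, and each has a periodic densest packing \cite{BF22}.
Fernique, Hashemi and Sizova \cite{FHS18} found the $164$ cases with three sizes, and asked whether a densest packing can always be chosen periodic (see \cite{FP23} for partial answers).
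Fernique later conjectured that some finite set of discs forces its compact packings to be non-periodic, and asked whether their existence is decidable \cite{Fer23}.

In space, $\delta(r,x)$ has mainly been explored numerically, by combining periodic phases \cite{HST12,KO21}.
Hopkins, Stillinger and Torquato \cite{HST12} expect quasicrystals to occur as well, but their search did not produce any.
Random Barlow stackings are of no help here, since they only tie with a crystal.\\

We show that, in space, non-overlapping alone can force aperiodicity, and that it can do so without any fine tuning.

\begin{theorem}\label{th:aperiodic}
There are an integer $n$, rational proportions $x$, a non-empty open set $U$ of radii $(r_2,\ldots,r_n)$ and a non-empty open set $V$ of positive masses such that, for all radii in $U$ and all masses in $V$:
\begin{enumerate}
\item among the packings with proportions $x$, the density $\delta(r,x)$ is reached, but neither by a packing that has a period nor by a phase separation into such packings;
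\item heaviest packings exist, and none of them has a period.
\end{enumerate}
\end{theorem}

Applied to the largest balls, the theorem of Hales and Ferguson gives
\begin{equation}\label{eq:kepler}
\delta(r,x)\leq\frac{\pi}{\sqrt{18}}\sum_i\frac{x_i}{x_1}\,r_i^3 .
\end{equation}
Equality means that the small balls can be lodged in the holes of a densest packing of the large ones.

\begin{theorem}\label{th:undecidable}
There is a fixed list $r$ of rational radii for which no algorithm can decide, given rational proportions $x$, whether equality holds in \eqref{eq:kepler}.
\end{theorem}

Both theorems come from a simulation of an arbitrary set of Wang cubes.
We fill the holes of the FCC packing with four families of slightly loose balls.
They touch from one hole to the next, and tiny differences between their radii carry the information.

Deriving non-periodic ground states from aperiodic tiles \cite{Ber66} goes back to Radin \cite{Rad85}.
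Mi\c{e}kisz \cite{Mie97} showed that their stability depends on tile counts having only boundary-order fluctuations.
Those works concern lattice models, whose interactions can be chosen freely.
Letting only prescribed groups of nearly equal radii share a hole is an idea used for finite disc packings in \cite{DFL10}.
Our use of invariant measures follows \cite{BR03}.\\

The number of sizes that we use is large, and we do not know whether two or three would do.
Our masses are not proportional to the volumes, so the case of space with neither proportions nor masses remains open.
We do not address the planar questions.

\section{Notations}

The index $i$ of the radius of a ball is its {\em type}.
Balls of radius $1$ are {\em hosts} and the others are {\em guests}.
The packings with given radii form a compact space $\Omega$, for the local convergence of the centres of each type.

A {\em random packing} is a translation-invariant probability measure $\mu$ on $\Omega$.
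Its {\em composition} $\rho(\mu)\in\R^n$ lists the mean numbers of centres of each type in a volume $\sqrt{32}$.
It depends continuously on $\mu$.
We have $\rho_1\leq1$, and the mean density is $\frac{\pi}{\sqrt{18}}\sum\rho_ir_i^3$.

A {\em limit} of a packing $P$ is a limit point, as $R\to\infty$, of the law of $P-y$, with $y$ uniform in $[-R,R]^3$.
It is a random packing, and its composition is the corresponding limit of the normalized counts of $P$.
A period of $P$ is almost surely a period under each of its limits.
{\em Phase separation} amounts to taking a convex combination of compositions.\\

A packing is {\em exact} if its hosts form a Barlow packing.
Their centres are then the vertices of a tiling by regular tetrahedra and octahedra of edge $2$, the {\em cells}.
Each host is a vertex of eight tetrahedra and six octahedra.
The centres of the octahedra and of the tetrahedra are the {\em O-sites} and the {\em T-sites}.
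The faces of the cells are the {\em windows}, and a window is {\em mixed} if it separates an octahedron from a tetrahedron.
If the two layers adjacent to a given layer are mirror images, each host of that layer belongs to a window between two tetrahedra.
Away from such layers the packing is FCC and all the windows are mixed.\\

To name the sites of the FCC packing we take $1/\sqrt2$ as the unit.
The O-sites are the $X\in(2\Z)^3$ whose coordinates sum to a multiple of $4$, and the hosts are at the other points of $(2\Z)^3$.
The T-sites are the points with odd coordinates.
The eight windows of $X$ lead to the T-sites $X+\sigma$, for $\sigma\in\{\pm1\}^3$.
The four windows of a T-site $Y$ lead to O-sites $Y-\sigma$.
These four vectors $\sigma$ are the {\em ports} of $Y$; any two of them differ in exactly two coordinates.
Two O-sites adjacent to a common T-site are {\em neighbours}.

\section{Hosts}

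We use the following form of the Kepler theorem \cite[\S1]{Hal05}.
Let $\Lambda$ be the set of centres of a saturated packing of unit balls.
Each $v\in\Lambda$ has a decomposition star, which records the nearby centres and ranges over a compact space.
There is a continuous function $\Delta\geq0$ on this space (a positive multiple of the maximal score minus the score) such that:
\begin{itemize}
\item[(H1)] $\displaystyle\sum_{v\in\Lambda\cap B(0,R)}\big(\sqrt{32}+\Delta(v)\big)\leq\operatorname{vol}B(0,R)+O(R^2)$;
\item[(H2)] if $\Delta=0$, the central ball touches twelve balls, arranged as in the FCC or the hexagonal close packing.
\end{itemize}
A non-empty packing in which every ball is surrounded as in (H2) is a Barlow packing \cite[\S1.3]{Hal12}.

\begin{lemma}\label{lem:hosts}
For each open set $\mathcal V\subset\Omega$ containing the exact packings, there is a constant $K$ such that every random packing satisfies $\mu(\Omega\setminus\mathcal V)\leq K(1-\rho_1(\mu))$.
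\end{lemma}

\begin{proof}
Given $P$, ignore its guests and add unit balls until the packing is saturated.
For $0<\varepsilon\leq1$, call a centre {\em bad} if it was added or if $\Delta\geq\varepsilon$ there.

For some $\varepsilon$, the absence of a bad centre in $B(0,1/\varepsilon)$ implies $P\in\mathcal V$.
Otherwise, counterexamples with $\varepsilon\to0$ would accumulate at a packing outside $\mathcal V$.
This packing would have hosts, all surrounded as in (H2) by compactness and continuity, so it would be exact.

Fix such an $\varepsilon$.
If $P$ has $H$ hosts in $B(0,R)$, then (H1) bounds the number of bad centres there by $(\operatorname{vol}B(0,R)-\sqrt{32}\,H)/\varepsilon+O(R^2)$.
Each $y$ with $P-y\notin\mathcal V$ is within $1/\varepsilon$ of a bad centre.
Divide by the volume, let $R\to\infty$ and apply the ergodic theorem.
\end{proof}

\section{Holes}

The guests come in four {\em families}, O, T, A and C.
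Their radii will be close to the {\em model radii}
$$
s_O=\sqrt2-1,\qquad s_T=\sqrt{3/2}-1,\qquad s_A\approx0.17656,\qquad s_C\approx0.12379.
$$
The first two are those of the balls inscribed at the O-sites and T-sites.

Each window of an octahedron spans, with the O-site, a simplex that we call a {\em corner}.
The ball inscribed between the three hosts and the O-ball of a corner has radius $s_A$.
Its centre is an {\em A-site}.

Near a mixed window, there is a ball of radius $s_C$ tangent to two given hosts of the window, to the A-ball and to the T-ball.
Its centre is a {\em C-site}.
The window has three C-sites, one leaning towards each edge, all at distance less than $0.1$ from its centre.\\

Start from the FCC packing and fill all the O-, T- and A-sites, and any one C-site per window.
The result is a packing, called a {\em model packing}, and its guests have no contacts other than those just described.
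This is checked in Appendix~\ref{sec:values}, with all the numerical facts used below.

We now show that the guests have nowhere else to go.
A site is {\em occupied} if a ball of its family is centred near it.
Here ``near'' refers to a uniform bound, which tends to $0$ as the radii tend to the model radii.

\begin{lemma}\label{lem:holes}
If the radii are close enough to the model radii, the following holds in every exact packing.
Consider a guest such that all the sites of the preceding families (in the order O, T, A, C) are occupied within distance $5$.
Then it is centred near a site of its own family, unless it is a C-ball centred within $0.1$ of the centre of a window between two tetrahedra.
\end{lemma}

\begin{proof}
By compactness, applied to each family in turn, it suffices to treat the model radii, with the preceding balls exactly at their sites and a strict inequality in the last case.

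If $p=\sum t_jp_j$ is a convex combination, then any point $y$ satisfies
\begin{equation}\label{eq:witness}
|p-y|^2=\sum t_j\big(|y-p_j|^2-|p-p_j|^2\big).
\end{equation}
Consider a polytope whose vertices $p_j$ are centres of balls.
Call $y$ a {\em witness of gap $s$} if it is within distance $s$ of each of these balls.
By \eqref{eq:witness}, a further ball centred in the polytope has radius at most $s$, and in case of equality it is centred at $y$.

{\bf O-balls.}
The centres of the cells are witnesses of gaps $s_O$ and $s_T<s_O$.

{\bf T-balls.}
Cut each octahedron into its eight corners.
The A-sites are witnesses of gap $s_A<s_T$.

{\bf A-balls.}
Also cut each tetrahedron into four simplices with apex at the T-site.
These have witnesses of gap $0.16<s_A$.

{\bf C-balls.}
Also cut each corner into four simplices with apex at the A-site.
The three that contain the O-site have witnesses of gap $0.115<s_C$.
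What remains is one bipyramid per window.
If its apexes are two A-sites, cut it along its axis into three simplices; they have witnesses of gap $0.1$.
If the window is mixed, cut it in the same way; the C-sites are witnesses of gap $s_C$.

Suppose finally that the apexes are two T-sites.
Let the centre $p$ of the C-ball be at distance $u$ from the axis and $z$ from the plane of the window, and put $D=u^2+z^2$.
We have
$$
\tfrac43-(1+s_C)^2<0.071,\qquad\tfrac16-(s_T+s_C)^2<0.046.
$$
Hence \eqref{eq:witness}, with $y$ the centre of the window, gives $D\leq0.071$.
Avoiding the nearest T-ball requires $z\leq\sqrt{3/2}\,(D+0.046)$.
Avoiding a host whose azimuth is within $\pi/3$ of that of $p$ requires $u\leq\frac{\sqrt3}{2}(D+0.071)$.
Thus
$$
\tfrac32(D+0.046)^2+\tfrac34(D+0.071)^2-D\geq0.
$$
This convex function of $D$ is negative at $0.01$ and at $0.071$, so $D<0.01$.
\end{proof}

Since $s_C>0.12$, a window then holds at most one C-ball.

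\section{Contacts}

Give each type of guest a real {\em deviation} $\varepsilon$, distinct types of a family having distinct deviations.
For a small $\eta>0$, a type whose model radius is $s$ will have its radius between
$$
r^-=s+\eta\varepsilon-\eta^2\qquad\text{and}\qquad r^+=s+\eta\varepsilon.
$$
Assign types to the guests of a model packing and move each guest $i$ by $\eta d_i$.
For hosts, put $\varepsilon=0$ and $d=0$.
To first order, a contact between two balls $i$ and $j$ imposes
\begin{equation}\label{eq:linear}
\mathbf n\cdot(d_i-d_j)\geq\varepsilon_i+\varepsilon_j,
\end{equation}
where $\mathbf n$ is the unit vector from $j$ to $i$ in the model packing.

An {\em O-cluster} consists of the hosts, the O-ball and the eight A-balls of an octahedron.
A {\em T-cluster} consists of the T-ball and the four C-balls of a tetrahedron whose windows are mixed, together with the four adjacent O-clusters.

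\begin{lemma}\label{lem:linear}
Fix the deviations. For $\eta$ small enough:
\begin{enumerate}
\item every solution of \eqref{eq:linear} on a model packing yields a packing with radii $r^+$;
\item if an exact packing with radii $r^-$ contains a cluster whose guests are near their sites, then \eqref{eq:linear} has a solution on this cluster.
\end{enumerate}
\end{lemma}

\begin{proof}
Order the balls as hosts, O, T, A, C.
The centre of each guest is interior to the convex hull of the centres of the earlier balls that it touches.
So \eqref{eq:linear} bounds the displacements, family after family, by a constant times the largest right-hand side in absolute value.
For small $\eta$, balls that were apart therefore stay apart.
Those that touched do not overlap, by \eqref{eq:linear} and the inequality $|p|\geq\mathbf n\cdot p$.
This proves the first point.

For the second, let $D$ be the largest distance from a guest of the cluster to its site.
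The actual displacements satisfy \eqref{eq:linear} with right-hand sides $\eta(\varepsilon_i+\varepsilon_j)+O(\eta^2+D^2)$.
Thus $D=O(\eta+D^2)$, and $D=O(\eta)$ because $D\to0$.
A cluster has finitely many choices of types and C-sites.
If one choice occurs for arbitrarily small $\eta$, any limit point of the displacements divided by $\eta$ solves \eqref{eq:linear}.
\end{proof}

There will be one type of O-ball and one type of T-ball.
The types of A-balls and C-balls are indexed by real {\em labels} $a$ and $c$, which are increasing affine functions of their deviations.

\begin{lemma}\label{lem:rules}
There are constants $\kappa>0$ and $0<\lambda<\frac14$ such that, for every $W>0$, one can choose $\varepsilon_O$, $\varepsilon_T$ and these two affine functions with the following properties.
\begin{enumerate}
\item On an O-cluster with labels $a_\sigma$, the system \eqref{eq:linear} is solvable if and only if some $v\in\R^3$ satisfies
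\begin{equation}\label{eq:O}
|v|_\infty\leq W,\qquad a_\sigma\leq\sigma\cdot v\quad\text{for all }\sigma\in\{\pm1\}^3.
\end{equation}
If $\sum a_\sigma=0$, the solution is unique.
\item Consider a T-cluster whose O-clusters satisfy \eqref{eq:O} and $\sum a_\sigma=0$.
Let $a_w$ and $c_w$ be the labels at its windows $w=1,\ldots,4$.
Then \eqref{eq:linear} is solvable for some choice of the C-sites if and only if some $y\in\R^4$ satisfies
\begin{equation}\label{eq:T}
\sum y_w=0,\qquad y_w\leq3,\qquad c_w-\kappa a_w\leq y_w+\lambda\max_{w'\neq w}y_{w'}\quad\text{for all }w.
\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
Put $\varepsilon_O=-\sqrt3\,W$ and $d_O=-\sqrt3\,v$.
The contacts of the O-ball with the hosts read $|v|_\infty\leq W$.

Let $\nu=-\sigma/\sqrt3$ be the unit normal of the window $\sigma$, pointing into the octahedron.
The three unit vectors from its hosts to its A-site have the same component $k\approx0.192$ along $\nu$, and their sum is $3k\nu$.
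The sum of these three contacts, and the contact with the O-ball, give
$$
\varepsilon_A/k\leq\nu\cdot d_A\leq\sigma\cdot v+\sqrt3\,W-\varepsilon_A.
$$
Define $a=(1+1/k)\varepsilon_A-\sqrt3\,W$.
Then $a_\sigma\leq\sigma\cdot v$ is necessary, and the choice $d_A=(\varepsilon_A/k)\nu$ shows that it is sufficient.
If $\sum a_\sigma=0$, all these inequalities are equalities, because the $\sigma$ sum to zero.
This determines $v$ and forces that choice of $d_A$.

Now let $\nu_1,\ldots,\nu_4$ be the outward unit normals of the tetrahedron.
Put $\varepsilon_T=-3$ and $y_w=-\nu_w\cdot d_T$.
The $y_w$ are arbitrary numbers of sum zero, and the contacts of the T-ball with the hosts read $y_w\leq3$.

Consider the C-site of the window $w$ that leans towards the edge shared with $w'$.
Let $\mathbf n_j$ be the unit vectors pointing to it from the four balls that it touches.
The one from the T-ball is a positive multiple of $\nu_w+\lambda\nu_{w'}$, with $\lambda\approx0.1998$.
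Choose $f_j>0$ with $\sum f_j\mathbf n_j=0$, scaled so that $f_T\mathbf n_T=\nu_w+\lambda\nu_{w'}$.
The four contacts can be solved for $d_C$ if and only if $\sum f_j(\varepsilon_C+\varepsilon_j+\mathbf n_j\cdot d_j)\leq0$, that is,
$$
\Big(\sum f_j\Big)\varepsilon_C-3f_T+f_A\Big(1+\frac{\mathbf n_A\cdot\nu_w}{k}\Big)\varepsilon_A\leq y_w+\lambda y_{w'}.
$$
As $\mathbf n_A\cdot\nu_w\approx-0.973$, the coefficient of $\varepsilon_A$ is negative.
The left-hand side can thus be written $c_w-\kappa a_w$, with $\kappa>0$ independent of $W$ and $c_w$ an increasing affine function of $\varepsilon_C$.
By symmetry, neither depends on the site.
Choosing the best $w'$ gives \eqref{eq:T}.
\end{proof}

\section{Blocks}

This section is purely combinatorial.
A {\em system} consists of an integer $N\geq8$ divisible by $4$ and of finite sets of {\em O-states} and {\em T-states}, with the following data.
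Each state has a {\em position}, which is a site of its kind modulo $N\Z^3$.
A T-state $\beta$ of position $Y$ specifies, for each port $\sigma$ of $Y$, an O-state $\beta(\sigma)$ of position $Y-\sigma$.

A {\em configuration} gives each O-site and T-site a state of that position, in such a way that $Y-\sigma$ has state $\beta(\sigma)$ whenever $Y$ has state $\beta$.\\

We number a set of $q\geq2$ Wang cubes by $\Z_q=\Z/q\Z$.
Let $M_i\subset\Z_q^2$ be the set of pairs that match in the direction $\mathbf e_i$.
A {\em tiling} is a map $t:\Z^3\to\Z_q$ with $(t(\xi),t(\xi+\mathbf e_i))\in M_i$ for all $\xi$ and for $i=1,2,3$.
We also fix a possibly empty set $M_0\subset\Z_q$ of {\em marked} cubes.

The point of the next proposition is that counting the states reveals nothing about the tiling except the marks.

\begin{proposition}\label{prop:blocks}
If the cubes admit a tiling, there is a system with the following properties.
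\begin{enumerate}
\item Each configuration splits into {\em blocks}, which are the translates of a finite set of sites by $qN\Z^3$.
Each block displays a cube.
These cubes form a tiling, and every tiling arises.
\item The number of occurrences of each state in a block depends only on whether its cube is marked, and the two lists of numbers differ.
Every state occurs in some configuration.
\item Blocks and cubes are read by a local rule that commutes with $N\Z^3$.
The reading and the count of states remain valid for a configuration defined only within a certain fixed distance of the block.
\end{enumerate}
\end{proposition}

\begin{proof}
Attach to each $\xi\in\Z^3$ variables $p_1,p_2,p_3,h,h',l_1,l_2,l_3$ in $\Z_q$ and $o,f_0,f_1,f_2,f_3$ in $\{0,1\}$.
The argument $\xi$ is omitted, and $[\,\cdot\,]$ is $1$ or $0$ according as the statement inside is true or false.
Impose the following separate constraints, for $i,j\in\{1,2,3\}$:
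\begin{align*}
&\text{(a)}&&p_j(\xi+\mathbf e_i)=p_j+[i=j],&&o=[p_1=p_2=p_3=0],\\
&\text{(b)}&&l_i=[p_i\neq-1]\,h,&&l_i=[p_i\neq-1]\,(h(\xi+\mathbf e_i)-1),\\
&\text{(c)}&&h'=h+p_1,&&f_0=[h\in M_0],\\
&\text{(d)}&&f_i=[(h,h'(\xi+q\mathbf e_i))\in M_i],\\
&\text{(e)}&&o\leq f_i,&&(o,f_0)\in\{0,1\}^2.
\end{align*}
The last one is always true; it only serves to bring two variables together.

By (a), a solution cuts $\Z^3$ into boxes of side $q$, whose first corners are the points where $o=1$.
By (b), on each box $h=t+p_1+p_2+p_3$ for a constant $t\in\Z_q$.
Read at the corners, (c), (d) and (e) say exactly that these constants form a tiling.
Conversely, every tiling gives a solution.\\

Take any one of these constraints, and list the values of its variables as $\xi$ runs over a box.
We claim that the resulting multiset depends only on $[t\in M_0]$.
This is clear for (a).
In (b) and (c) at most one counter $p_i$ appears.
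When it is fixed, $h$ and $h(\xi+\mathbf e_i)$ are each equidistributed as another counter varies, and the remaining variable is determined.
In (d) the pair is
$$
(t+p_1+p_2+p_3,\ t'+2p_1+p_2+p_3),
$$
where $t'$ belongs to the next box, so it takes each value of $\Z_q^2$ exactly $q$ times.
In particular, each of $f_0,\ldots,f_3$ equals $1$ a fixed number of times.
In (e), $o=1$ exactly once, and there $f_i=1$ and $f_0=[t\in M_0]$.
The claim follows.
Note that $(o,f_0)=(1,1)$ occurs precisely in the marked boxes.\\

Consider the graph that joins each constraint to its variables.
By general position, it can be drawn $\Z^3$-periodically in $\R^3$, with polygonal edges that meet only at common endpoints.
The {\em star} of a variable is the union of the closed edges at it.
Dilate the drawing by $N$.
An O-site {\em carries} a variable if its closed Voronoi cell, in the lattice of O-sites, meets the star.
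A T-site carries the variables of its four O-sites.

The O-sites that carry a given variable are connected through neighbours.
Indeed, the star is connected, and the sites whose Voronoi cells contain a given point are the vertices of a Delaunay face.
For each constraint, some O-site carries all its variables.
Finally, distinct stars meet only at constraints.
So, by compactness, for large $N$ the variables carried by any one site all belong to a single constraint.

Define the state of a site as its position together with the values that it carries, up to translation by $N\Z^3$.
Keep only the states that occur in some solution, and define $\beta(\sigma)$ by restriction.
In a configuration, each variable gets a single value, by connectedness, and each constraint is checked at some site.
Configurations are thus the same as solutions.

Attach each site, in an $N\Z^3$-periodic way, to a constraint that contains its variables.
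A block is the set of sites attached to the constraints of a box.
The claim gives the second point.
The third holds because every step above involves only bounded distances.
\end{proof}

\section{Labels}

We fix a system and turn its states into labels.\\

For each O-state $\alpha$ choose $v_\alpha\in(0.9W,W)^3$, so that the coordinates of all these vectors are linearly independent over $\Q$.
The labels of the A-balls are the numbers $\sigma\cdot v_\alpha$.
Each of them determines $\sigma$ and $\alpha$.
Rescale $W$ and the $v_\alpha$ together so that any two of these labels differ by more than $5/\kappa$.\\

Next, put
$$
\omega_1=\frac{1-3\lambda}{1-\lambda^2},\qquad\omega_2=1-\lambda\omega_1,\qquad\omega_3=\omega_4=1.
$$
Then $0<\omega_1<\omega_2<1$, and for every $y\in\R^4$
\begin{equation}\label{eq:omega}
\omega_1(y_1+\lambda y_2)+\sum_{i=2}^4\omega_i(y_i+\lambda y_1)=y_1+y_2+y_3+y_4.
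\end{equation}
For each T-state $\beta$, number its ports $\sigma_1,\ldots,\sigma_4$.
Choose $e^\beta\in\R^4$ very close to $(2,0,-\omega_1,-\omega_1)$, with $\omega\cdot e^\beta=0$.
Do this so that the numbers $\omega_ie^\beta_i$, for all $\beta$ and all $i\geq2$, are linearly independent over $\Q$.
The labels of the C-balls are the numbers
$$
\kappa\,\sigma_i\cdot v_{\beta(\sigma_i)}+e_i^\beta .
$$
A ball with this label has {\em request} $\sigma_i\cdot v_{\beta(\sigma_i)}$, {\em excess} $e_i^\beta$ and {\em weight} $\omega_i$.
It is {\em high} if $i=1$ and {\em middle} if $i=2$.
The excesses are distinct and lie in $(-1,3)$, so these labels are distinct.
All the types are now defined, and we fix $\eta$ small enough for Lemmas~\ref{lem:holes} and \ref{lem:linear}.

\begin{lemma}\label{lem:O}
If eight labels satisfy \eqref{eq:O}, then $\sum a_\sigma\leq0$.
If equality holds, at most one label exceeds $2W$.
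If moreover one does, there are a unique O-state $\alpha$ and a unique symmetry $g$ of the cube $\{\pm1\}^3$ such that $a_\sigma=(g\sigma)\cdot v_\alpha$ for all $\sigma$.
\end{lemma}

\begin{proof}
Summing \eqref{eq:O} gives the inequality, and equality forces $a_\sigma=\sigma\cdot v$.
For $\sigma\neq\sigma'$ we then have $a_\sigma+a_{\sigma'}\leq4W$, whence the second statement.

Let $\mathbf 1=(1,1,1)$ and $\tau_j=\mathbf 1-2\mathbf e_j$, so that $\tau_1+\tau_2+\tau_3=\mathbf 1$.
The positive labels are the numbers $\mathbf 1\cdot v_\alpha>2.7W$ and $\tau_j\cdot v_\alpha<1.1W$.
After a symmetry, the label that exceeds $2W$ is $a_{\mathbf 1}=\mathbf 1\cdot v_\alpha$.
Each $a_{\tau_j}=a_{\mathbf 1}-2v_j$ is positive and at most $2W$.
It is thus of the form $\tau_{k_j}\cdot v_{\alpha_j}$, and
$$
\mathbf 1\cdot v_\alpha=\sum_{j=1}^3\tau_{k_j}\cdot v_{\alpha_j}.
$$
The coordinates of each $\tau_k$ sum to $1$, so linear independence gives $\alpha_j=\alpha$ for all $j$, and then $\sum\tau_{k_j}=\mathbf 1$.
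The $k_j$ are therefore distinct, and $v=v_\alpha$ after a permutation of the coordinates.
Uniqueness holds because the labels are distinct.
\end{proof}

\begin{lemma}\label{lem:T}
Suppose that the labels at four windows satisfy \eqref{eq:T}.
\begin{enumerate}
\item The request at each window $w$ is at most $a_w$.
\item If equality holds at all four, then $5\,\#\{\text{high balls}\}+\#\{\text{middle balls}\}\leq6$.
\item If equality holds again, the weighted sum of the excesses is at most $0$.
If it is $0$, the four C-balls have the four labels of one T-state.
\end{enumerate}
Conversely, the four labels of a T-state satisfy \eqref{eq:T} when each $a_w$ equals the request.
\end{lemma}

\begin{proof}
The right-hand side of \eqref{eq:T} is less than $4$ and the excesses are greater than $-1$.
A request thus exceeds $a_w$ by less than $5/\kappa$, hence not at all.

In case of equality, $c_w-\kappa a_w$ is the excess.
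Number the windows so that $y_1\geq\cdots\geq y_4$.
The right-hand sides of \eqref{eq:T} are then
$$
y_1+\lambda y_2\ \geq\ y_2+\lambda y_1\ \geq\ y_3+\lambda y_1\ \geq\ y_4+\lambda y_1.
$$
They dominate, term by term, the list $e$ of the excesses in decreasing order.
So $\omega\cdot e\leq0$, by \eqref{eq:omega}.
Up to a small error, two high balls would give $\omega\cdot e\geq2\omega_2$, and one high ball with two middle ones would give $\omega\cdot e\geq\omega_1$.
This proves the second point.

Equality there means one high ball and one middle ball, and then $\omega\cdot e$ is the weighted sum of the excesses.
If the high ball belongs to $\beta$, it contributes $-\omega_2e_2^\beta-e_3^\beta-e_4^\beta$.
By linear independence, the sum vanishes only if the other excesses are $e_2^\beta$, $e_3^\beta$ and $e_4^\beta$.

Conversely, solve $y_1+\lambda y_2=e_1^\beta$ and $y_i+\lambda y_1=e_i^\beta$ for $i\geq2$.
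The $y_i$ sum to zero, by \eqref{eq:omega}.
The first is close to $2/(1-\lambda^2)<3$, and the others are negative.
\end{proof}

A configuration prescribes the labels of all the guests.
An O-site of state $\alpha$ has the label $\sigma\cdot v_\alpha$ at its window $\sigma$.
A T-site of state $\beta$ has the $i$-th label of $\beta$ at its port $\sigma_i$.
Call a packing {\em perfect} if, up to isometry, its hosts are FCC and its guests are those of a model packing, near their sites, with the labels prescribed by a configuration.

These labels satisfy \eqref{eq:O}, with $v=v_\alpha$, and they satisfy \eqref{eq:T}.
The solutions of \eqref{eq:linear} on different clusters agree, by the uniqueness in Lemma~\ref{lem:rules}.
So, by Lemma~\ref{lem:linear}, {\em every configuration is realized by a perfect packing, for all radii between $r^-$ and $r^+$.}

It remains to exclude that different cells are oriented incoherently.

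\begin{lemma}\label{lem:rigid}
Suppose that the hosts are FCC and that all the equalities of Lemmas~\ref{lem:O} and \ref{lem:T} hold in every cell.
Then, up to isometry, the labels are prescribed by a configuration.
If the hypothesis holds in a large ball, the conclusion holds in that ball, except within a bounded distance of its boundary.
\end{lemma}

\begin{proof}
Each site has a state, whose position we denote by $\pi$, and each O-site $X$ has a symmetry $g_X$.
The request at the window between $X$ and $Y=X+\sigma$ equals the label of the A-ball.
So this window has the port $g_X\sigma$ of the state $\beta$ of $Y$, and $X$ has the state $\beta(g_X\sigma)$.
In particular, $\pi(Y)\equiv\pi(X)+g_X\sigma$ modulo $N$.

A neighbour of $X$ can be written $X'=X+\sigma+\sigma'$, where $\sigma$ and $\sigma'$ differ in one coordinate.
Both are adjacent to the T-sites $X+\sigma$ and $X+\sigma'$, so
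$$
\pi(X')-\pi(X)\equiv g_X\sigma+g_{X'}\sigma'\equiv g_X\sigma'+g_{X'}\sigma .
$$
Since $N\geq8$, the last two vectors are equal; call them $d$.
The vectors $g_X\sigma$ and $-g_{X'}\sigma'$ are distinct ports of one state, so $d$ has exactly two non-zero coordinates.
The distinct vectors $g_X\sigma$ and $g_X\sigma'$ both agree with $d/2$ in these coordinates.
Hence $d=g_X(\sigma+\sigma')$, that is,
$$
\pi(X')-\pi(X)\equiv g_X(X'-X).
$$
The four O-sites around a T-site are mutual neighbours.
Their symmetries therefore agree on their differences, which span $\R^3$.
So $g_X$ is a constant $g$, and $\pi(X)\equiv gX+X_0$ for some O-site $X_0$.
The isometry $X\mapsto gX+X_0$ turns the states into a configuration.
The argument is local, which gives the last statement.
\end{proof}

\section{Counting}

Take the system of Proposition~\ref{prop:blocks}.
Let $\rho^0$ and $\rho^1$ list the numbers of guests of each type per O-site in an unmarked and in a marked block, with first coordinate $1$ for the hosts.
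These are rational vectors, and they are distinct when both kinds of block occur.

\begin{proposition}\label{prop:counting}
There are an affine form $\ell$ on $\R^n$ and a constant $K$ such that, for all radii between $r^-$ and $r^+$ and every random packing $\mu$:
\begin{enumerate}
\item $\ell(\rho(\mu))\geq0$, with equality if and only if almost every packing is perfect;
\item if no cube is marked, $|\rho(\mu)-\rho^0|\leq K\,\ell(\rho(\mu))$.
\end{enumerate}
\end{proposition}

\begin{proof}
Deflating the guests changes neither types nor compositions, so we may assume that the radii are $r^-$.
Table~\ref{tab:scores} defines nine scores.
A cell obeys {\em rule $k$} if its $k$-th score is zero.

\begin{table}[hbtp]
\centering
\begin{tabular}{c|l|l}
$k$ & cell & score\\
\hline
1 & octahedron & (number of O-balls) $-\,1$\\
2 & tetrahedron & (number of T-balls) $-\,1$\\
3 & octahedron & (number of A-balls) $-\,8$\\
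4 & tetrahedron & (number of C-balls at its windows) $-\,4$\\
5 & octahedron & sum of the labels $a_\sigma$\\
6 & octahedron & (number of labels above $2W$) $-\,1$\\
7 & tetrahedron & sum over its windows of (request $-\,a_w$)\\
8 & tetrahedron & $5\,\#\{\text{high balls}\}+\#\{\text{middle balls}\}-6$\\
9 & tetrahedron & weighted sum of the excesses
\end{tabular}
\caption{The scores. In the fourth, a C-ball at a window between two tetrahedra counts for one half in each.}
\label{tab:scores}
\end{table}

In an exact packing, if the rules before $k$ hold within distance $20$ of a cell, its $k$-th score is at most $0$.
This follows from Lemma~\ref{lem:holes} for $k\leq4$, and from Lemmas~\ref{lem:linear} to \ref{lem:T} for $k\geq5$.
Rule $4$ forces all the windows of a tetrahedron to be mixed, so it forces the stacking to be FCC.\\

Now let $P$ be any packing, and fix $R_0$ much larger than all the distances used below.
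A point $y$ is {\em regular} if, on $B(y,R_0)$, the packing $P$ agrees with an exact packing after each ball is moved by less than $10^{-3}$.
Around such a point, the cells can be read on $P$ itself: their edges join the hosts at distance less than $2.1$.
Assign each O-, T- and A-ball to the cell that contains its centre, and each A- and C-ball to the window with the nearest centre.
Wherever Lemma~\ref{lem:holes} applies, these assignments are the same as in the exact packing.
So the scores have the same sign property.

Let $Z_0$ be the set of irregular points.
At step $k$, {\em examine} the cells whose centres are at distance more than $20k$ from $Z_{k-1}$.
Form $Z_k$ by adding to $Z_{k-1}$ the centres of those that break rule $k$.
By induction, the earlier rules hold within distance $20$ of an examined cell.
The scores take finitely many values, so an examined cell that breaks the rule has a score at most $-\gamma$, for a constant $\gamma>0$.

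Let $b_k$ be the probability that $Z_k$ meets $B(0,1)$.
By stationarity, the mean number, per unit volume, of balls within a fixed distance of $Z_k$ is $O(b_k)$.
Lemma~\ref{lem:hosts} gives $b_0=O(1-\rho_1)$.\\

Sum the $k$-th scores of the examined cells in a large cube.
Share the constant term of each score equally among the hosts of the cell.
Away from $Z_{k-1}$ and from the boundary, each host then receives the same amount.
Each guest of the families concerned is counted with total coefficient one, by Lemma~\ref{lem:holes} (for $k=7$ we also use that all the windows are mixed).
Up to errors near $Z_{k-1}$ and the boundary, the sum is therefore a fixed linear form $\varphi_k$ in the numbers of balls of each type.
Let $I_k$ be the mean number of points of $Z_k\setminus Z_{k-1}$ per unit volume.
Taking expectations and letting the cube grow, we get
$$
\varphi_k(\rho)/\sqrt{32}\leq-\gamma I_k+O(b_{k-1}).
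$$
As $b_k\leq b_{k-1}+\frac{4\pi}{3}I_k$, there are positive constants $K_k$ and $K_k'$, independent of $\mu$, such that
$$
b_k\leq K_kb_{k-1}-K_k'\varphi_k(\rho).
$$
Chaining these nine inequalities gives positive constants $L_0,\ldots,L_9$ such that
\begin{equation}\label{eq:main}
b_9+(1-\rho_1)\leq\ell(\rho):=L_0(1-\rho_1)-\sum_{k=1}^9L_k\varphi_k(\rho).
\end{equation}

Thus $\ell\geq0$.
If almost every packing is perfect, then $\rho_1=1$ and all the scores vanish, so $\ell=0$.
Conversely, suppose that $\ell=0$.
Then $\rho_1=1$, so almost every packing is exact, by Lemma~\ref{lem:hosts} and because the exact packings form a closed set.
Also $b_9=0$, so all the rules hold everywhere.
By Lemmas~\ref{lem:holes} and \ref{lem:rigid}, the packing is perfect.

Finally, suppose that no cube is marked.
We use the local forms of Lemma~\ref{lem:rigid} and Proposition~\ref{prop:blocks}.
Every guest far enough from $Z_9$ belongs to a well-defined block, and these blocks are disjoint and have the same content.
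Away from $Z_9$ there is also one host per octahedron.
Hence $\rho=\tau\rho^0+O(b_9)$ for some real $\tau$.
The first coordinate gives $\tau=\rho_1+O(b_9)$, and \eqref{eq:main} gives the second point.
\end{proof}

\section{Conclusion}

\begin{proof}[Proof of Theorem~\ref{th:aperiodic}]
Culik and Kari \cite{CK95} constructed a set of Wang cubes that admits tilings, none of which is invariant under a non-zero translation.
Use this set, with no marked cube.
Let $U$ be the open box between $r^-$ and $r^+$, and let $x$ be proportional to $\rho^0$.

A period of a perfect packing would preserve the labels, hence the states, their positions and the blocks.
It would give a period of the tiling.
So perfect packings have no period.
By Proposition~\ref{prop:counting}, every limit of a packing that has a period satisfies $\ell>0$.

Perfect packings have proportions $x$ and reach the bound \eqref{eq:kepler}.
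Any packing with these proportions and this density has a limit of composition $\rho^0$, and $\ell(\rho^0)=0$.
It therefore has no period.
Since $\ell$ is affine, $\rho^0$ is not a convex combination of compositions with $\ell>0$ either.
This proves the first point.

Write $\ell(\rho)=m^*\cdot(\rho^0-\rho)$.
Every type occurs in every block.
Deleting all the balls of type $i$ from a perfect packing thus gives $m_i^*\rho_i^0>0$, so $m_i^*>0$.
Let $V$ be the set of positive $m$ with $|m-m^*|<1/(2K)$.
For $m\in V$ and every composition $\rho$,
$$
m\cdot(\rho^0-\rho)\geq\ell(\rho)-|m-m^*|\,|\rho-\rho^0|\geq\tfrac12\ell(\rho).
$$
Perfect packings are thus heaviest.
Every heaviest packing has a limit with $\ell=0$, and so has no period.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:undecidable}]
Let $\theta^*=1-\sum_{k\in H}4^{-k}$, where $H$ is a recursively enumerable but non-recursive set of positive integers.
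This number is not computable, but the rationals above it can be enumerated.
Let $S\subset\{0,1\}^\Z$ be the set of sequences in which every factor of length $k$ has at most $\theta^*k+1$ ones.
It is a subshift whose forbidden words can be enumerated.

By \cite[Theorem 10]{DRS12}, or \cite{AS13}, any such subshift is simulated by Wang tiles.
That is, there are a finite tile set and a map from it to $\{0,1\}$ under which the planar tilings give exactly the arrays whose rows all equal one sequence of $S$.
Make the tiles into cubes, with a single colour on their top and bottom faces.
Mark those that map to $1$, and fix rational radii between $r^-$ and $r^+$.

For $\theta\in[0,1]$, put $\rho^\theta=(1-\theta)\rho^0+\theta\rho^1$, and let $x^\theta$ be proportional to $\rho^\theta$.
We claim that equality holds in \eqref{eq:kepler} for $x^\theta$ if and only if $\theta\leq\theta^*$.

If $\theta\leq\theta^*$, the sequence $\lfloor(j+1)\theta\rfloor-\lfloor j\theta\rfloor$ belongs to $S$.
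Repeating a corresponding planar tiling in every layer gives a perfect packing of composition $\rho^\theta$, so equality holds.
In particular $\ell(\rho^\theta)=0$ for these $\theta$, and hence for all $\theta$.

Conversely, if equality holds, compactness gives a random packing of composition $\rho^\theta$.
It is almost surely perfect, by Proposition~\ref{prop:counting}.
In a large region of a perfect packing, the fraction of marked blocks is at most $\theta^*+o(1)$.
As $\rho^0\neq\rho^1$, we get $\theta\leq\theta^*$.

For rational $\theta$, the proportions $x^\theta$ are rational and can be computed from $\theta$.
An algorithm deciding equality would therefore compute $\theta^*$.
\end{proof}

\appendix

\section{Numerical values}
\label{sec:values}

Consider a half-plane bounded by the axis of a window and passing through the midpoint of one of its edges.
Let $u$ be the distance to the axis and $z$ the height, counted positively towards an octahedron.
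The O-site is $(0,\sqrt{2/3})$.
A T-site on the other side is $(0,-1/\sqrt6)$.
The squared distance from $(u,z)$ to the centres of the two hosts of the edge is $1+(1/\sqrt3-u)^2+z^2$.\\

The A-site $(0,z_A)$ is given by $z_A=\sqrt{2/3}-s_O-s_A$ and $(1+s_A)^2=\frac43+z_A^2$.
This is linear in $s_A$, and gives
$$
s_A\approx0.176557,\qquad z_A\approx0.225726.
$$
The C-site $(u_C,z_C)$ is given by
\begin{align*}
(1+s_C)^2&=1+(1/\sqrt3-u_C)^2+z_C^2,\\
(s_T+s_C)^2&=u_C^2+(z_C+1/\sqrt6)^2,\\
(s_A+s_C)^2&=u_C^2+(z_C-z_A)^2.
\end{align*}
Taking differences makes $u_C$ and $z_C$ affine in $s_C$, and leaves a quadratic equation.
One root is $1$, which corresponds to the third host.
The other gives
$$
s_C\approx0.12379,\qquad u_C\approx0.06895,\qquad z_C\approx-0.06660.
$$
This point is at distance less than $0.096$ from the centre of the window.
It is interior to the simplex spanned by the two hosts, the A-site and the T-site.\\

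A mixed window spans a bipyramid with its O-site and T-site.
The A-site and the C-sites are at distances more than $0.34$ and $0.23$, respectively, from the faces of this bipyramid.
Their balls thus lie in its interior.
The only other balls that meet it are the five at its vertices.
The A-site is at distance more than $0.63$ from the T-site.
A C-site is at distance more than $0.88$ from the O-site, and more than $1.22$ from the centre of the third host.
So the model packings are packings, with only the stated contacts.\\

Table~\ref{tab:witnesses} gives the witnesses used in Lemma~\ref{lem:holes}.

\begin{table}[hbtp]
\centering
\begin{tabular}{l|l|l}
simplex & witness $(u,z)$ & distances to the balls\\
\hline
three hosts, T & $(0,-0.03)$ & $0.155$, $0.154$\\
two hosts, O, A & $(0.25,0.36)$ & $0.112$, $0.106$, $0.107$\\
two hosts, two A & $(0.15,0)$ & $0.087$, $0.094$
\end{tabular}
\caption{Witnesses, with distances rounded to three decimals.}
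\label{tab:witnesses}
\end{table}

Finally, the constants of Lemma~\ref{lem:rules} are
$$
k=\frac{z_A}{1+s_A}\approx0.192,\qquad
\mathbf n_A\cdot\nu_w=\frac{z_C-z_A}{s_A+s_C}\approx-0.973.
$$
In these coordinates $\nu_w=(0,1)$ and $\nu_{w'}=(\frac{2\sqrt2}{3},-\frac13)$, so
$$
\frac{2\sqrt2\,\lambda}{3-\lambda}=\frac{u_C}{z_C+1/\sqrt6}\approx0.2018,
\qquad\lambda\approx0.1998.
$$

\end{document}
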